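\documentclass[11pt]{article}

\usepackage{a4wide,amsthm,amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{observation}{Observation}

\newcommand{\bm}{\,|\,}
\newcommand{\rev}[1]{#1^{*}}
\newcommand{\hh}{\widetilde{h}}
\newcommand{\free}{\rightsquigarrow}

\begin{document}

\title{Pseudolinear drawings of $K_n$ with $n^{1.24}$ halving edges}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct pseudolinear drawings of the complete graph $K_n$ with
$\Omega(n^{1.24})$ halving edges or, in dual terms, arrangements of $n$
pseudolines whose middle level has $\Omega(n^{1.24})$ vertices. More generally,
for every $0\le k\le \frac{n-2}{2}$ we obtain a drawing in which the number of
$k$-edges is at least
$$
\frac{1}{10}\,n\,(k+1)^{\gamma},\qquad \gamma=\log_{40}\frac{97}{40}>0.24 .
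$$
The previous lower bounds were of the form $n\,e^{\Omega(\sqrt{\log k})}$ and go
back to Klawe, Paterson and Pippenger in 1982. The known upper bound is
$O(nk^{1/3})$.

It follows that the conjecture of Erd\H{o}s, Lov\'asz, Simmons and Straus, by
which $n$ points have at most $n^{1+o(1)}$ halving edges, is false for
pseudolines. In particular, it cannot be proved by an argument that applies to
all allowable sequences. We also obtain drawings with polynomially more edges
close to the halving position than was known, which limits the possible lower
bounds for $(\le k)$-edges.

The proof iterates one explicit substitution on words.
\end{abstract}

\section{Introduction}

Let $S$ be a set of $n$ points in the plane, no three on a line. For
$0\le k\le\frac{n-2}{2}$, a segment spanned by $S$ is a \emph{$k$-edge} if its
supporting line leaves exactly $k$ points of $S$ on one side. It is a
\emph{halving edge} if $k=\lfloor\frac{n-2}{2}\rfloor$. To find the largest
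possible number of $k$-edges is one of the central problems of combinatorial
geometry; see the survey by Wagner~\cite{Wag} for its history and applications.

The problem is closely tied to crossing numbers. Write $e_k$ for the number of
$k$-edges and $E_k=e_0+\dots+e_k$ for the number of \emph{$(\le k)$-edges}.
By~\cite{AF,LVWW}, the straight-line drawing of $K_n$ on $S$ has
$$
3\binom n4-\sum_k k\,(n-k-2)\,e_k
$$
crossings. A drawing therefore has few crossings when its edges gather near the
halving position. Aichholzer, Garc\'{\i}a, Orden and Ramos~\cite{AGOR} limited
this concentration by a lower bound on $E_k$. They deduced bounds for the
rectilinear crossing number and for the halving edges of small sets, and they
asked about the structure of the sets with the most halving edges. Here we
approach the question from the other side, and show that the concentration can
be much stronger than in any construction known to us.

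Let $h(n)$ be the maximum number of halving edges of $n$ points.
Lov\'asz~\cite{Lov} and Erd\H{o}s, Lov\'asz, Simmons and Straus~\cite{ELSS}
showed that $h(n)$ is $\Omega(n\log n)$ and $O(n^{3/2})$, and in~\cite{ELSS} it is
conjectured that $h(n)=n^{1+o(1)}$. Dey~\cite{Dey} proved $h(n)=O(n^{4/3})$, and
T\'oth~\cite{Toth} constructed sets with $n\,e^{\Omega(\sqrt{\log n})}$ halving
edges; see also Nivasch~\cite{Niv}. A recent preprint~\cite{OAI} lowers the upper
bound to $O(n^{4/3-\varepsilon})$ for an unspecified $\varepsilon>0$.

Much of this theory uses only the order in which the points appear when they are
projected onto a rotating line. That information is abstracted by the
\emph{allowable sequences} of Goodman and Pollack~\cite{GP}, which describe
pseudolinear drawings of $K_n$ and, dually, arrangements of pseudolines. Let
$\hh(n)\ge h(n)$ be the maximum number of halving edges in this setting. The bound
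of~\cite{AGOR} on $E_k$ and its improvement both hold for allowable
sequences~\cite{ABFLS,ACFLS}. So does Dey's bound $O(nk^{1/3})$ on $e_k$, by
Tamaki and Tokuyama~\cite{TT} and Sharir and Smorodinsky~\cite{SS}. Moreover,
$\hh(n)=h(n)$ for all $n\le27$~\cite{ACFLS}. As for lower bounds, Klawe, Paterson
and Pippenger~\cite{KPP} proved $\hh(n)\ge n\,e^{\Omega(\sqrt{\log n})}$ in 1982,
long before the same was done for points. To our knowledge, no bound
$\hh(n)=\Omega(n^{1+c})$ with $c>0$ has been obtained since.

In Section~\ref{sec:subst} we reduce the search for such a bound to a finite
problem. We label the elements of an allowable sequence by integers and replace
each of them by a block. It then suffices to find one good way of moving two
blocks past each other.

In Section~\ref{sec:lb} we solve the finite problem. A very small example already
gives $\hh(n)=\Omega(n^{6/5})$. A larger one gives, for all
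$0\le k\le\frac{n-2}{2}$, an allowable sequence with
$$
e_k\ \ge\ \frac1{10}\,n\,(k+1)^{\gamma},\qquad
\gamma=\log_{40}\frac{97}{40}=0.2401\ldots
$$
The exponent of $\hh(n)$ thus lies between $1.24$ and $4/3$. For
$k=(\frac12-\varepsilon)n$ we also obtain sequences with
$E_k\le\binom n2-\Omega(\varepsilon^{0.76}n^2)$. All these results concern
pseudolines. We do not claim that the sequences are realized by straight lines,
and we obtain no new bound on $h(n)$.

Two ideas are taken from the earlier constructions~\cite{KPP,Toth,Niv}. One is to
replace each element by a bundle. The other is to let an auxiliary element zigzag
across the middle position while two bundles cross there, which doubles the
number of halving edges. In T\'oth's and Nivasch's constructions every halving
edge receives an auxiliary point of its own, so each doubling costs more than the
one before. The new ingredient is that our auxiliary elements are handed on from
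bundle to bundle and used again. Their number is proportional to the number of
bundles, and every step has the same cost.

\section{Substituting blocks for letters}
\label{sec:subst}

By an \emph{allowable sequence} on $n$ elements we mean a half-period of a simple
one, that is, a sequence of $\binom n2$ transpositions of adjacent entries that
turns $(1,\dots,n)$ into $(n,\dots,1)$. Each pair of elements is transposed
exactly once. A transposition is \emph{at position $i$} if it exchanges the
entries in places $i$ and $i+1$, and it is then called a $j$-edge, where
$j=\min\{i-1,\,n-i-1\}$. For the sequence of a point set this agrees with the
geometric definition. Every allowable sequence comes from $n$ points joined in
pairs by pseudolines, with the same meaning of $j$-edges~\cite{GP}.

It will be convenient to let several elements share a label. A \emph{word} is a
finite sequence $w_1\cdots w_n$ of integers, called \emph{letters}. If
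$w_i>w_{i+1}$, the operation that exchanges these two letters is a \emph{switch at
position $i$}. The switch is \emph{tight} if $w_i=w_{i+1}+1$. A \emph{run} is a
sequence of switches performed one after the other. Thus, in a run, a letter may
move right past smaller letters and left past larger ones.

\begin{lemma}\label{lem:complete}
For every run on a word of length $n$ there is an allowable sequence on $n$
elements that begins with transpositions at the same positions as the switches of
the run.
\end{lemma}

\begin{proof}
Number the $n$ occurrences of letters by their initial places. After two
occurrences have been switched, the smaller letter precedes the larger one, so
they are never switched again. Hence the run starts from $(1,\dots,n)$ and
transposes each pair at most once. As long as the current permutation is not
$(n,\dots,1)$, it has two adjacent entries in increasing order, and these have not
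been transposed yet. We transpose them and repeat.
\end{proof}

For a word $A$, let $\rev A$ be $A$ read backwards, and let $A+c$ be obtained by
adding $c$ to each letter. Juxtaposition of words means concatenation, and $A^p$
consists of $p$ copies of $A$.

Let $\lambda$ be a positive integer and let $A$ be a word of length $m$ with
letters in $\{0,1,\dots,2\lambda-1\}$. An \emph{exchange} of \emph{size} $m$ is a
run
$$
\text{from}\quad(\rev A+\lambda)\,A\qquad\text{to}\qquad A\,(\rev A+\lambda).
$$
Its \emph{yield} is its number of tight switches at the central position $m$. The
two blocks may have letters in common, and equal letters are never switched. An
exchange therefore restores the two blocks as words, but it can move individual
elements from one block to the other.

\begin{lemma}\label{lem:subst}
Suppose that there is an exchange of size $m$ and yield $N$. If a run on a word of
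length $n$ has $e$ tight switches at position $i$, then some run on a word of
length $mn$ has at least $Ne$ tight switches at position $mi$.
\end{lemma}

\begin{proof}
Replace each letter $s$ by the block
$$
B_s=\begin{cases} A+\lambda s&\text{if $s$ is even,}\\
\rev A+\lambda s&\text{if $s$ is odd.}\end{cases}
$$
We claim that for all $s'>s$ there is a run from $B_{s'}B_s$ to $B_sB_{s'}$, and
that for $s'=s+1$ it can be chosen with $N$ tight switches at its central
position.

If $s'\ge s+2$, every letter of $B_{s'}$ is at least $\lambda s+2\lambda$, and
hence larger than every letter of $B_s$. We move the letters of $B_s$ to the left,
one by one.

If $s'=s+1$ and $s$ is even, we add $\lambda s$ to all letters of the given
exchange.

Finally, let $s'=s+1$ with $s$ odd. If a switch at position $j$ turns a word $u$
of length $2m$ into $v$, then a switch of the same two letters at position $2m-j$
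turns $\rev v$ into $\rev u$. Reversing all words of the exchange, and taking them
in the opposite order, therefore gives a run from $(A+\lambda)\,\rev A$ to
$\rev A\,(A+\lambda)$ with $N$ tight switches at position $m$. Adding $\lambda s$
to all its letters completes the proof of the claim.

Now replace each switch of the given run by the corresponding run on two adjacent
blocks. For a switch at position $i$, the centre of these two blocks is at
position $mi$. Each of the $e$ tight switches at position $i$ thus produces $N$
tight switches at position $mi$.
\end{proof}

Since the switches produced are again tight, the lemma can be iterated.

\begin{lemma}\label{lem:iterate}
Suppose that there is an exchange of size $m\ge2$ and yield $N\ge m$, and put
$\delta=\log_m(N/m)$. Then for all $0\le k\le\frac{n-2}{2}$ there is an allowable
sequence on $n$ elements with at least
$$
\frac{m}{4N}\,n\,(k+1)^{\delta}
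$$
transpositions at position $k+1$. All of them are $k$-edges.
\end{lemma}

\begin{proof}
Let $M=m^t$ be the power of $m$ with $M\le k+1<mM$, and let
$L=\lfloor (n-k-1)/M\rfloor$. Since $n-k-1\ge n/2\ge M$, we have $L\ge n/(4M)$.

Start with the decreasing word $L,L-1,\dots,0$. For $j=L-1,\dots,0$ in turn, move
the letter $j$ to the front. All the letters it passes are larger, and the last of
them is $j+1$. So this is a run with $L$ tight switches at position~$1$.

Applying Lemma~\ref{lem:subst} $t$ times, we get a run on a word of length
$(L+1)M$ with at least $LN^t$ switches at position $M$. Put $k+1-M$ further
letters in front of the word; they take no part in the run. The switches just
counted are now at position $k+1$, and the length is $LM+k+1\le n$. Append idle
letters to reach length $n$, and use Lemma~\ref{lem:complete}. The number of
transpositions at position $k+1$ is at least
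$$
LN^t\ \ge\ \frac n4\Bigl(\frac Nm\Bigr)^t=\frac n4\,M^{\delta}\ \ge\
\frac n4\Bigl(\frac{k+1}{m}\Bigr)^{\delta}=\frac{m}{4N}\,n\,(k+1)^\delta .
$$
They are $k$-edges because $k\le n-k-2$.
\end{proof}

\section{Lower bound for $k$-edges}
\label{sec:lb}

By Lemma~\ref{lem:iterate}, a single exchange whose yield exceeds its size gives a
polynomial gain. All letters in this section are single digits. A bar marks the
central position, an arrow $\to$ denotes the switch at the bar, and an arrow
$\free$ denotes a run in which no letter crosses the bar.

We begin with the simplest example, in which the mechanism is easy to see.

\begin{lemma}\label{lem:small}
For every $p\ge1$ there is an exchange of size $p+2$ and yield $2p$.
\end{lemma}

\begin{proof}
Take $\lambda=2$ and $A=0\,1^p\,2$, so that $\rev A+2=4\,3^p\,2$. For
$0\le i\le p$ let
$$
T_i=0\,1^i\,4\,3^{p-i}\bm 2\,1^{p-i}\,3^i\,2 .
$$
The exchange starts with
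$$
4\,3^p\,2\bm 0\,1^p\,2\ \to\ 4\,3^p\,0\bm 2\,1^p\,2\ \free\ T_0 .
$$
For $i<p$, the word $T_i$ has the letters $3\bm21$ at the bar. On them we perform
$$
3\bm 21\ \to\ 2\bm 31\ \free\ 2\bm 13\ \to\ 1\bm 23 ,
$$
where both central switches are tight. We then move this $1$ to the left past
$4\,3^{p-i-1}$ and this $3$ to the right past $1^{p-i-1}$, which gives $T_{i+1}$.
The last step is
$$
T_p=0\,1^p\,4\bm 2\,3^p\,2\ \to\ 0\,1^p\,2\bm 4\,3^p\,2 ,
$$
and the resulting word is $A\,(\rev A+2)$.
\end{proof}

With $p=10$ we get $\hh(n)=\Omega(n^{\log_{12}20})$, and $\log_{12}20>6/5$.

\begin{observation}
The auxiliary element in this exchange is the first letter $2$. It arrives with
the block $4\,3^p\,2$, zigzags across the bar, and leaves with the block
$0\,1^p\,2$. The second letter $2$ does not move, but it changes blocks in the
opposite direction. So both blocks are again equipped for their next encounter,
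however many encounters they have already had.
\end{observation}

In Lemma~\ref{lem:small} the ratio of yield to size tends to $2$. To bring it
close to $3$ we use two auxiliary elements, and we give the bulk of each block two
alternating labels.

\begin{lemma}\label{lem:large}
For every $q\ge1$ there is an exchange of size $2q+8$ and yield at least $6q+1$.
\end{lemma}

\begin{proof}
Take $\lambda=3$ and
$$
A=1135\,(23)^q\,2440,\qquad\text{so that}\qquad \rev A+3=3775\,(65)^q\,8644 .
$$
The run from $(\rev A+3)\,A$ to $A\,(\rev A+3)$ has three stages.

{\it Stage 1.} We count none of the switches in this stage. The initial word is
$$
3775\,(65)^q\,8644\ 1135\,(23)^q\,2440 .
$$
Move the two letters $1$ to the front; they pass only larger letters. Then move
the pair $86$ to the right past $44\,35\,(23)^q\,2$, where all letters are less
than $6$. The word is now
$$
11\,3775\,(65)^q\,44\,35\,(23)^q\,2\,86\,440 .
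$$
Next move the first $5$ to the left past $77$, move the last $5$ to the right past
$(23)^q\,2$, and then move the $0$ to the left past $58644$. As
$3\,(23)^q\,2=(32)^{q+1}$, the result is
$$
1135\ \ 77\,(65)^q\,44\bm(32)^{q+1}\,0\ \ 58644 ,
$$
with $2q+8$ letters on each side of the bar. The prefix $1135$ and the suffix
$58644$ do not move again, and we omit them until the end of the proof.

{\it Stage 2.} For $0\le i\le q$ let
$$
T_i=(23)^i\,77\,(65)^{q-i}\,44\bm(32)^{q+1-i}\,0\,(56)^i .
$$
Stage 1 ended in $T_0$. For $i<q$, the word $T_i$ has the letters $6544\bm32$ at
the bar. On them we perform
\begin{align*}
6544\bm32&\ \to\ 6543\bm42\ \free\ 6543\bm24\\
&\ \to\ 6542\bm34\ \free\ 6524\bm34\\
&\ \to\ 6523\bm44\ \free\ 2365\bm44\\
&\ \to\ 2364\bm54\ \free\ 2346\bm54\\
&\ \to\ 2345\bm64\ \free\ 2345\bm46\\
&\ \to\ 2344\bm56 .
\end{align*}
The six central switches exchange the pairs $43$, $32$, $43$, $54$, $65$ and $54$,
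so all of them are tight. Now move the new pair $23$ to the left past
$77\,(65)^{q-i-1}$, and the new pair $56$ to the right past $(32)^{q-i}\,0$. This
gives $T_{i+1}$. After $q$ rounds, with $6q$ tight central switches in all, we
reach
$$
T_q=(23)^q\ 7744\bm320\ (56)^q .
$$

{\it Stage 3.} On the seven middle letters of $T_q$ we perform
\begin{align*}
7744\bm320\ \free\ 7447\bm320&\ \to\ 7443\bm720\ \free\ 7443\bm207\\
&\ \to\ 7442\bm307\ \free\ 2447\bm037\\
&\ \to\ 2440\bm737\ \free\ 2440\bm377 .
\end{align*}
The second central switch exchanges the pair $32$ and is tight. With the prefix
and the suffix restored, the final word is
$$
1135\,(23)^q\,2440\bm377\,(56)^q\,58644 .
$$
Since $(56)^q\,5=5\,(65)^q$, this word is $A\,(\rev A+3)$.
\end{proof}

Our main result follows.

\begin{theorem}\label{thm:main}
Let $\gamma=\log_{40}\frac{97}{40}>0.24$. For all $n\ge2$ and
$0\le k\le\frac{n-2}{2}$ there is an allowable sequence on $n$ elements, and hence
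a pseudolinear drawing of $K_n$, with
$$
e_k\ \ge\ \frac1{10}\,n\,(k+1)^\gamma .
$$
In particular, $\hh(n)\ge\frac1{14}\,n^{1+\gamma}$ for every $n\ge 2$.
\end{theorem}

\begin{proof}
Lemma~\ref{lem:large} with $q=16$ gives an exchange of size $m=40$ and yield at
least $N=97$. The proofs of Lemmas~\ref{lem:subst} and~\ref{lem:iterate} use $N$
only as a lower bound for the yield, and $m/(4N)=10/97>1/10$. This proves the
first statement. For halving edges we have $k+1=\lfloor n/2\rfloor\ge n/3$, and
$3^\gamma<1.4$.
\end{proof}

\begin{observation}
The same construction can be read in other ways. In the wiring diagram of an
allowable sequence, the transpositions at position $k+1$ are the vertices with
exactly $k$ pseudolines below them. So the $k$-level of an arrangement of $n$
pseudolines can have $\Omega(nk^{0.24})$ vertices. Likewise, for $1\le k\le n/2$, a
primitive sorting network~\cite{Knuth} without redundant comparators can have
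$\frac1{10}nk^\gamma$ comparators between its lines $k$ and $k+1$. Equivalently,
the generator $s_k$ can occur that many times in a reduced word of the symmetric
group $S_n$, a quantity studied in~\cite{GGJNP}.
\end{observation}

We now turn to $(\le k)$-edges. For $k=(\frac12-\varepsilon)n$ with fixed
$\varepsilon$ and large $n$, every allowable sequence has
$E_k\ge\binom n2-O(\varepsilon^{1/2}n^2)$, by~\cite{ACFLS}. The next theorem shows
that the exponent $1/2$ cannot be replaced by any number larger than
$1-\gamma<0.76$. The earlier constructions did not exclude any exponent below $1$.

\begin{theorem}\label{thm:lek}
Let $k\ge0$ and suppose that $w=\lfloor n/2\rfloor-1-k$ is positive. Then there is
an allowable sequence on $n$ elements with
$$
E_k\ \le\ \binom n2-\frac1{30}\,n^{1+\gamma}\,w^{1-\gamma}.
$$
\end{theorem}

\begin{proof}
Let $\ell=\lfloor n/(2w)\rfloor$. Then $\ell\ge1$, and so $\ell\ge n/(4w)$. By
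Theorem~\ref{thm:main}, there is an allowable sequence on $2\ell$ elements with at
least $\ell^{1+\gamma}/5$ transpositions at position $\ell$. If each element $j$
is given the label $-j$, this sequence becomes a run.

Replace each letter by $w$ equal letters, and each switch by the $w^2$ switches
that move one such group past the other. Then add idle letters at both ends, so
that the word has length $n$ and its former centre is at position
$c=\lfloor n/2\rfloor$. Each of the original central switches has become $w^2$
switches at positions $i$ with $|i-c|\le w-1$. For these positions,
$$
\min\{i-1,\,n-i-1\}\ \ge\ c-w=k+1 .
$$
Lemma~\ref{lem:complete} therefore gives an allowable sequence in which at least
$$
\frac{w^2\,\ell^{1+\gamma}}{5}\ \ge\ \frac{n^{1+\gamma}\,w^{1-\gamma}}{5\cdot4^{1+\gamma}}
\ \ge\ \frac1{30}\,n^{1+\gamma}\,w^{1-\gamma}
$$
of the $\binom n2$ transpositions are not $(\le k)$-edges.
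\end{proof}

\section{Concluding Remarks}

We have shown that the number of halving pseudolines can exceed $n$ by a power of
$n$. This leaves two possibilities for point sets. Either the conjecture
of~\cite{ELSS} is false, or $h(n)$ and $\hh(n)$ have different polynomial orders
of growth, although they agree for all $n\le27$. In the second case, every proof
of the conjecture must use a property of straight lines that pseudolines lack.

Our bound does not meet the upper bound $O(n^{4/3})$, and we have no reason to
think that the exchange of Lemma~\ref{lem:large} is the best one. We close with
three questions.

\begin{itemize}
\item Is $\hh(n)=n^{4/3-o(1)}$? By Lemma~\ref{lem:iterate} and~\cite{TT}, the
  yield of an exchange of size $m\ge2$ is at most $m^{4/3}$. Exchanges of yield
  $m^{4/3-o(1)}$ would give a positive answer and, together with~\cite{OAI}, would
  separate $\hh(n)$ from $h(n)$.
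\item Does $\log\hh(n)/\log n$ converge? If so, is the limit the supremum of
  $\log N/\log m$ over all exchanges?
\item It is conjectured in~\cite{AGOR} that point sets with the fewest crossings
  have the most halving edges. By Theorem~\ref{thm:main}, the pseudolinear version
  would force crossing-minimal drawings to have $\Omega(n^{1.24})$ halving edges.
  Do they?
\end{itemize}

\begin{thebibliography}{99}

\bibitem{ABFLS} B.~M. \'Abrego, J.~Balogh, S.~Fern\'andez-Merchant, J.~Lea\~nos and
G.~Salazar. An extended lower bound on the number of $(\le k)$-edges to
generalized configurations of points and the pseudolinear crossing number of
$K_n$. \emph{J. Combin. Theory Ser. A} 115 (2008), 1257--1264.

\bibitem{ACFLS} B.~M. \'Abrego, M.~Cetina, S.~Fern\'andez-Merchant, J.~Lea\~nos and
G.~Salazar. On $\le k$-edges, crossings, and halving lines of geometric drawings
of $K_n$. \emph{Discrete Comput. Geom.} 48 (2012), 192--215.

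\bibitem{AF} B.~M. \'Abrego and S.~Fern\'andez-Merchant. A lower bound for the
rectilinear crossing number. \emph{Graphs Combin.} 21 (2005), 293--300.

\bibitem{AGOR} O.~Aichholzer, J.~Garc\'{\i}a, D.~Orden and P.~Ramos. New lower
bounds for the number of $(\le k)$-edges and the rectilinear crossing number of
$K_n$. \emph{Discrete Comput. Geom.} 38 (2007), 1--14.

\bibitem{Dey} T.~K. Dey. Improved bounds for planar $k$-sets and related problems.
\emph{Discrete Comput. Geom.} 19 (1998), 373--382.

\bibitem{ELSS} P.~Erd\H{o}s, L.~Lov\'asz, A.~Simmons and E.~G. Straus. Dissection
graphs of planar point sets. In \emph{A Survey of Combinatorial Theory},
North-Holland, 1973, 139--149.

\bibitem{GGJNP} C.~Gaetz, Y.~Gao, P.~Jiradilok, G.~Nenashev and A.~Postnikov.
Repeatable patterns and the maximum multiplicity of a generator in a reduced word.
Preprint, 2022.

\bibitem{GP} J.~E. Goodman and R.~Pollack. Semispaces of configurations, cell
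complexes of arrangements. \emph{J. Combin. Theory Ser. A} 37 (1984), 257--293.

\bibitem{KPP} M.~Klawe, M.~Paterson and N.~Pippenger. Inversions with
$n2^{\Omega(\sqrt{\log n})}$ transpositions at the median. Unpublished manuscript,
1982.

\bibitem{Knuth} D.~E. Knuth. \emph{Axioms and Hulls}. Lecture Notes in Computer
Science 606, Springer, 1992.

\bibitem{Lov} L.~Lov\'asz. On the number of halving lines. \emph{Ann. Univ. Sci.
Budapest. E\"otv\"os Sect. Math.} 14 (1971), 107--108.

\bibitem{LVWW} L.~Lov\'asz, K.~Vesztergombi, U.~Wagner and E.~Welzl. Convex
quadrilaterals and $k$-sets. In \emph{Towards a Theory of Geometric Graphs},
Contemp. Math. 342, AMS, 2004, 139--148.

\bibitem{Niv} G.~Nivasch. An improved, simple construction of many halving edges.
In \emph{Surveys on Discrete and Computational Geometry}, Contemp. Math. 453, AMS,
2008, 299--305.

\bibitem{OAI} OpenAI. A power saving for planar halving lines. Preprint, September
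2026, \texttt{github.com/openai/math}.

\bibitem{SS} M.~Sharir and S.~Smorodinsky. Extremal configurations and levels in
pseudoline arrangements. In \emph{Algorithms and Data Structures (WADS 2003)},
Lecture Notes in Computer Science 2748, Springer, 2003, 127--139.

\bibitem{TT} H.~Tamaki and T.~Tokuyama. A characterization of planar graphs by
pseudo-line arrangements. \emph{Algorithmica} 35 (2003), 269--285.

\bibitem{Toth} G.~T\'oth. Point sets with many $k$-sets. \emph{Discrete Comput.
Geom.} 26 (2001), 187--194.

\bibitem{Wag} U.~Wagner. $k$-sets and $k$-facets. In \emph{Surveys on Discrete and
Computational Geometry}, Contemp. Math. 453, AMS, 2008, 443--513.

\end{thebibliography}

\end{document}
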